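\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sech}{\operatorname{sech}}
\begin{document}
\title[KdV equation]{Long-time asymptotics for the KdV equation with square integrable initial profiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the long-time behavior in $L^2(\R)$ of the solution to the KdV equation for every real initial profile $q_0\in L^2(\R)$. Apart from solitons, the solution is a modulated wave of size $t^{-1/2}$ whose amplitude and wave number are given by the Zakharov-Manakov formula. For summable $q_0$ the classical formula for the phase holds as well, provided that $\int_{|x|>L}q_0^2=o(1/\log L)$. Here $o$ cannot be replaced by $O$.
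\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper starts from an idea used by Grudsky, Remling and Rybkin \cite{GRR}: the reflection coefficient of a potential supported on a half line can be built from its Titchmarsh-Weyl $m$-function, and therefore requires no decay. In \cite{GRR} this leads to a determinant formula for solutions of the Korteweg-de Vries (KdV) equation. We cut a solution in two at a moving point and use the same idea for the main task of the inverse scattering transform (IST), the description of the solution for large times.

Consider the Cauchy problem ($x\in\R$, $t>0$)
\begin{equation}\label{KdV}
\partial_tq-6q\partial_xq+\partial_x^3q=0,\qquad q(x,0)=q_0(x),
\end{equation}
under

\begin{hypothesis}\label{H1}
$q_0$ is a real-valued function in $L^2(\R)$.
\end{hypothesis}

Let $-\kappa_1^2<-\kappa_2^2<\dots$ be the negative eigenvalues of $\mathbb L_{q_0}=-\partial_x^2+q_0$; there may be infinitely many. Let $m_\pm$ be the half line $m$-functions, and put
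\begin{equation}\label{nu}
\nu(k)=-\frac1{2\pi}\log\frac{4\im m_+\,\im m_-}{|m_++m_-|^2}\,(k^2+i0).
\end{equation}
If $q_0$ is summable and $r$ is its right reflection coefficient, then $\nu=-\frac1{2\pi}\log(1-|r|^2)$. Our main result (Theorem \ref{T1}) is that, with $k=\sqrt{-x/12t}$,
\begin{equation}\label{main}
\begin{split}
q(x,t)={}&-\sum_{j\le J(t)}2\kappa_j^2\sech^2\kappa_j(x-x_j(t))\\
&+1_{x<0}\sqrt{\frac{4k\nu(k)}{3t}}\,\sin\bigl(16k^3t+\phi(x,t)\bigr)+o_{L^2(\R)}(1)
\end{split}
\end{equation}
as $t\to\infty$. The phase $\phi$ varies slowly: $\partial_x\phi=o(t^{-1/2})$ uniformly in $x$. The substance of \eqref{main} is its second line, which identifies the radiation up to an error that vanishes in the conserved norm. The solitons then come out of a count of the $L^2$ mass.

The phase can be computed under

\begin{hypothesis}\label{H2}
$q_0\in L^1(\R)\cap L^2(\R)$ is real-valued and
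\[
\int_{|x|>L}q_0(x)^2\,dx=o(1/\log L),\qquad L\to\infty .
\]
\end{hypothesis}

In this case \eqref{main} holds (Theorem \ref{T2}) with $\phi$ replaced by
\begin{equation}\label{phase}
\begin{split}
\phi_0(k,t)={}&-\frac\pi4-\arg r(k)+\arg\Gamma(1+i\nu(k))-\nu(k)\log48k\\
&+4\sum_j\arctan\frac{\kappa_j}k-2\int_{-k}^k\frac{(k-s)\,\nu(s)}{(k-s)^2+t^{-1}}\,ds .
\end{split}
\end{equation}
Where $\nu$ is H\"older continuous, the last term is $-\nu(k)\log(4k^2t)$ plus a convergent term, and we recover the familiar logarithmic correction. The decay rate in Hypothesis \ref{H2} is sharp (Theorem \ref{T3}).

We now recall what is known. For rapidly decaying data, formulas of the type \eqref{main}--\eqref{phase} go back to Zakharov-Manakov \cite{ZM} and Ablowitz-Segur \cite{AS}. The soliton region was treated by Eckhaus-Schuur \cite{ES}. The oscillatory region is handled by the isomonodromy method of Its \cite{Its} and the steepest descent method of Deift-Zhou \cite{DZ93}; for KdV see \cite{DVZ} and Grunert-Teschl \cite{GT}. These results are pointwise and come with rates. They assume polynomial decay, which makes $r$ regular. The extensions to weighted Sobolev spaces for the NLS and modified KdV equations \cite{DZ03,CL} also rest on regularity of $r$. PDE methods give dispersive decay for small localized data on a long but finite time interval \cite{IKT}. For the Benjamin-Ono equation, soliton resolution was recently obtained from an explicit formula that is special to that equation \cite{GGM}.

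On the other hand, \eqref{KdV} is globally well-posed in $L^2$ \cite{Bou} and in $H^{-1}$ \cite{KV}. For $L^2$ potentials the positive spectrum may have an essentially arbitrary singular part \cite{KS}, and classical scattering data are not available. This is why \cite{KV} regards the IST as unpromising in such classes. Even for data in $L^1\cap L^2$ supported on a half line, the IST was constructed only recently \cite{Ryb26}. We are not aware of an earlier derivation of the oscillatory term in \eqref{main} without polynomial weights.

Our method does not solve an inverse problem. We rescale the transfer matrix of the Lax pair near the stationary point and show that every limit is an entire function whose logarithmic derivative is linear. This forces the solution to contain the wave in \eqref{main} along almost every ray. The trace formula then shows that there is no room for anything else.

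Several ingredients are borrowed. The transfer matrix viewpoint on integrable flows is that of \cite{Rem}. Rescaling transfer matrices at a boundary point of the $m$-function was used for another purpose in \cite{ELS}. The Weber equation appears here for the same reason as in \cite{Its,DZ93}. Section \ref{S2} adapts arguments of Deift-Killip \cite{DK} and Killip-Simon \cite{KS} to the regularized determinant of \cite{Ryb10,KVZ}. We test the solution against wave packets as in \cite{IT}, and Section \ref{S5} uses almost analytic extensions as in \cite{DMM}.

Section \ref{S2} deals with $m$-functions and the trace formula, and Section \ref{S3} with their time evolution. Section \ref{S4} contains the scaling limit, which is the core of the paper. Section \ref{S5} prepares the computation of the phase. The main results are stated and proved in Section \ref{S6}.

\section{The Titchmarsh-Weyl $m$-functions and the trace formula}\label{S2}

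In this section $v\in L^2(\R)$ is real, $\|\cdot\|$ is the $L^2$ norm, and $-\kappa_j^2$ and $\nu$ refer to $\mathbb L_v$. Unless stated otherwise, $k$ lies in the quadrant $\mathcal Q=\{\re k>0,\ \im k>0\}$ and $z=k^2\in\C^+$. Let $\psi_\pm$ be the solutions of $\mathbb L_v\psi=z\psi$ that are square integrable at $\pm\infty$. Then $m_\pm(x,z)=\pm\psi_\pm'(x)/\psi_\pm(x)$ are Herglotz functions of $z$, and they depend continuously on $v$.

\begin{definition}[Reflection coefficients]
Following \cite{GRR}, we put
\[
\rho_\pm(x,k)=\frac{ik-m_\pm(x,k^2)}{ik+m_\pm(x,k^2)} .
\]
\end{definition}

With a solution $\psi$ we associate the vector $\Psi=\frac12(\psi+\psi'/ik,\ \psi-\psi'/ik)^T$. If $\sigma_1,\sigma_3$ are the Pauli matrices, then
\begin{equation}\label{sys}
\partial_x\Psi=\left(ik\sigma_3+\frac v{2ik}\begin{pmatrix}1&1\\-1&-1\end{pmatrix}\right)\Psi .
\end{equation}
The vectors of $\psi_+$ and $\psi_-$ are multiples of $(1,\rho_+)^T$ and $(\rho_-,1)^T$. Since $\im(ik+m_\pm)>\re k$,
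\begin{equation}\label{disc}
|1+\rho_\pm|\le\frac{2|k|}{\re k},\qquad|\rho_\pm|\le\frac{|k|+\im k}{\re k}.
\end{equation}
Integrating the Riccati equation that follows from \eqref{sys}, we get
\begin{equation}\label{ric}
\rho_\pm(x,k)=\frac1{2ik}\int_0^\infty e^{2iks}v(x\pm s)\bigl(1+\rho_\pm(x\pm s,k)\bigr)^2ds ,
\end{equation}
and hence
\begin{equation}\label{rho}
|\rho_\pm(x,k)|\le\frac{2|k|}{(\re k)^2}\int_0^\infty e^{-2s\im k}|v(x\pm s)|\,ds .
\end{equation}

For $\im k>0$ the operator $(\mathbb L_0-k^2)^{-1}v$ is Hilbert-Schmidt, and we put
\[
a(k)=\det\nolimits_2\bigl(1+(\mathbb L_0-k^2)^{-1}v\bigr).
\]
This function is analytic in $k$, continuous in $v$, and bounded in terms of $k$ and $\|v\|$. Its zeros are the points $i\kappa_j$, and they are simple. If also $v\in L^1$, then $a^\circ=a\exp(\frac i{2k}\int v)$ is the reciprocal of the transmission coefficient (the Jost-Pais formula). See \cite{Sim} for these facts.

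Let $a_\pm(x,k)$ be the determinants of the potentials $v_\pm=v1_{\pm(\cdot-x)>0}$. Subscripts $\pm$ on $a^\circ$, and on $F$ and $\mu$ below, have the same meaning. For $v\in L^1\cap L^2$ the Jost solutions $f_\pm\sim e^{\pm ikx}$, $x\to\pm\infty$, have the vectors
\begin{equation}\label{jost}
e^{ikx}a_+^\circ\,(1,\rho_+)^T,\qquad e^{-ikx}a_-^\circ\,(\rho_-,1)^T .
\end{equation}
Their determinant is $a^\circ$. By continuity, for all $v\in L^2$,
\begin{equation}\label{prod}
a=a_+a_-(1-\rho_+\rho_-),\qquad1-\rho_+\rho_-=\frac{2ik\,(m_++m_-)}{(ik+m_+)(ik+m_-)} .
\end{equation}
Put $F(z)=ik\log a(k)$, where $\log a\to0$ as $k\to\infty$ along $\arg k=\pi/4$. Then
\begin{equation}\label{cut}
F=F_++F_-+ik\Lambda,\qquad\Lambda=\log(1-\rho_+\rho_-),\qquad|\im\Lambda|\le2\pi ,
\end{equation}
because the four factors in the last fraction of \eqref{prod} take values in $\C^+$.

\begin{lemma}[Trace formula]\label{trace}
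We have $F(z)=\int(\lambda-z)^{-1}d\mu(\lambda)$, where
\begin{equation}\label{mu}
d\mu=\sqrt\lambda\,\nu(\sqrt\lambda)\,d\lambda\ \text{ on }[0,\infty),\qquad d\mu=\sqrt{|\lambda|}\,\#\{j:-\kappa_j^2<\lambda\}\,d\lambda\ \text{ on }(-\infty,0),
\end{equation}
and
\begin{equation}\label{mass}
\|v\|^2=8\mu(\R)=16\int_0^\infty k^2\nu(k)\,dk+\frac{16}3\sum_j\kappa_j^3 .
\end{equation}
For every $x$, the boundary values satisfy, for a.e. $k>0$,
\begin{equation}\label{unit}
\log|a|=\pi\nu,\qquad|a_\pm|^2(1-|\rho_\pm|^2)=1,
\end{equation}
and
\begin{equation}\label{planch}
\int_0^\infty k^2|\rho_\pm(x,k)|^2dk\le\frac\pi8\|v_\pm\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
For compactly supported $v$, \eqref{unit} is classical, and the Poisson-Jensen formula and its limit as $k\to i\infty$ read
\begin{equation}\label{PJ}
\log a^\circ=\frac1i\int_\R\frac{\nu(s)\,ds}{s-k}+\sum_j\log\frac{k-i\kappa_j}{k+i\kappa_j},\qquad\frac12\int v=\int_\R\nu-2\sum_j\kappa_j .
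\end{equation}
Together they give the representation of $F$ with the measure \eqref{mu}. For any $v\in L^2$ and $K=(\mathbb L_0+\kappa^2)^{-1}v$ we have, as $\kappa\to\infty$,
\[
\log a(i\kappa)=-\tfrac12\operatorname{tr}K^2+O(\kappa^{-9/2}),\qquad4\kappa^3\operatorname{tr}K^2\to\|v\|^2 .
\]
Thus $\kappa^2F(-\kappa^2)\to\|v\|^2/8$. This proves \eqref{mass} for compactly supported $v$, and \eqref{planch} follows from $|\rho_\pm|^2\le2\log|a_\pm|$.

Now approximate a general $v$ by its truncations. In the limit $F$ is the Cauchy transform of a positive measure $\mu$ with support bounded below, and $8\mu(\R)=\|v\|^2$ by the same asymptotics. By \eqref{disc} the boundary values of $\rho_\pm$ converge weakly on compact subsets of $(0,\infty)$, so \eqref{planch} persists.

Since $\im\Lambda$ is bounded, $\Lambda/(z+i)$ is in the Hardy space $H^2(\C^+)$. Hence \eqref{cut} shows that $\mu-\mu_+-\mu_-$ is absolutely continuous. Cut $v$ at $-N$ and at $N$. The measure of the middle piece is absolutely continuous, so the singular part of $\mu$ has mass at most $\frac18\int_{|x|>N}v^2$. It therefore vanishes. Stieltjes inversion gives \eqref{mu} on the negative half line, and the density $\pi^{-1}\sqrt\lambda\log|a|$ on the positive one.

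It remains to prove \eqref{unit}. By \eqref{jost} and continuity, $\exp(ikx-\frac i{2k}\int_0^xv)\,a_+(1,\rho_+)^T$ solves \eqref{sys}. For real $k$ the system conserves $|\Psi_1|^2-|\Psi_2|^2$, so $|a_+|^2(1-|\rho_+|^2)$ does not depend on $x$. As $x\to+\infty$, both $\log|a_+|$ and $\rho_+$ tend to zero locally in measure, by $8\mu_+(\R)=\|v_+\|^2$ and \eqref{planch}. So the constant is $1$. The same holds with the minus sign, and then \eqref{prod} gives $\log|a|=\pi\nu$.
\end{proof}

We have $\log|a|=(\re k\,\im F-\im k\,\re F)/|k|^2$ and $|F|\le\mu(\R)/\im z$. Hence, for bounded $k\in\mathcal Q$ with $\re k$ bounded away from zero,
\begin{equation}\label{abound}
-C\le\log|a|\le C(1+\im F),\qquad|F|^2\le\mu(\R)\,\frac{\im F}{\im z},
\end{equation}
where $C$ depends on $v$ only through $\|v\|$. The last inequality is Cauchy-Schwarz.

\section{The transfer matrix of the flow}\label{S3}

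By \cite{Bou}, the KdV flow extends from the Schwartz class to a continuous map $q_0\mapsto q$ from $L^2$ to $C([0,T];L^2)$, for every $T$, and it conserves the $L^2$ norm. This is the solution we consider. We write $\rho_\pm(x,t,k)$, $a_\pm(x,t,k)$, etc., for the objects of Section \ref{S2} with $v=q(\cdot,t)$.

For Schwartz solutions let $M(x,t)=\int_0^\infty q_0-\int_x^\infty q(\cdot,t)$. Then $M(0,0)=0$, $\partial_xM=q$, and
\[
\frac d{dt}\int gM\,dx=\int(3gq^2-g''q)\,dx,\qquad g\in C_0^\infty(\R).
\]
These relations show that $M$ extends to all $L^2$ solutions, continuously in the data. Choosing for $g$ a smooth probability density adapted to the interval $[-1-t,0]$, we get
\begin{equation}\label{M}
|M(x,t)|\le C+\sup_{-1-t\le s\le0}\left(\Bigl|\int_s^xq(\cdot,t)\Bigr|+\Bigl|\int_s^0q_0\Bigr|\right)\le C(1+|x|+t)^{1/2}.
\end{equation}
Put
\begin{equation}\label{Psi}
\theta=kx+4k^3t-\frac M{2k},\qquad\boldsymbol\Psi(x,t,k)=\begin{pmatrix}1&\rho_-\\\rho_+&1\end{pmatrix}\begin{pmatrix}e^{i\theta}a_+&0\\0&e^{-i\theta}a_-\end{pmatrix}.
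\end{equation}
For Schwartz solutions, by \eqref{jost}, the columns of $\boldsymbol\Psi$ are the vectors of $e^{\pm4ik^3t}f_\pm$, up to factors that depend only on $k$. So they solve both equations of the Lax pair, and $\det\boldsymbol\Psi=a(k)$ is conserved. By continuity, for every $L^2$ solution the columns solve \eqref{sys}, and $a$, $F$, $\mu$, $\nu$ and $\kappa_j$ do not depend on $t$.

\begin{lemma}\label{transfer}
The matrix $T(x,t,k)=\boldsymbol\Psi(x,t,k)\boldsymbol\Psi(0,0,k)^{-1}$ extends analytically to $\re k>0$, with
\begin{equation}\label{sym}
\det T=1,\qquad\overline{T(\bar k)}=\sigma_1T(k)\sigma_1 .
\end{equation}
For bounded $k\in\mathcal Q$ with $\re k$ bounded away from zero,
\begin{equation}\label{Tbound}
\log\|T\|\le|\im\theta|+C\Bigl(1+\sum_\pm\im F_\pm(x,t,z)+\sum_\pm\im F_\pm(0,0,z)\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
The bound follows from \eqref{disc} and \eqref{abound}. For Schwartz solutions $T$ is the transfer matrix of the Lax pair written in the variables $\Psi$. It is thus analytic for $k\ne0$ and satisfies \eqref{sym}. Along a sequence of Schwartz approximations, \eqref{Tbound} and \eqref{sym} show that the subharmonic functions $\log\|T\|\geq0$ are bounded in $L^1_{loc}(\{\re k>0\})$. They are therefore locally bounded, and Vitali's theorem applies.
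\end{proof}

For real $k$, \eqref{sym} says that $T$ preserves $|\Psi_1|^2-|\Psi_2|^2$ and commutes with $\Psi\mapsto\sigma_1\overline\Psi$.

\begin{lemma}\label{sol}
Let $e_j(\cdot,t)$ be the normalized eigenfunction of $\mathbb L_{q(\cdot,t)}$ for $-\kappa_j^2$, and let $x_j(t)$ be a maximum point of $|e_j(\cdot,t)|$. Then $x_j(t)=4\kappa_j^2t+O(t^{1/2})$. Any weak $L^2$ limit point $v_j$ of $q(\cdot+x_j(t),t)$ satisfies $\|v_j\|^2\ge\frac{16}3\kappa_j^3$, with equality only if $v_j=-2\kappa_j^2\sech^2\kappa_jx$.
\end{lemma}

\begin{proof}
Consider Schwartz approximations first. The functions $a_\pm\rho_\pm$ are analytic in $\C^+$ and symmetric under $k\mapsto-\bar k$. By \eqref{rho} they are at most $C\|v_\pm\|/(\re k)^2$ on a small circle around $i\kappa_j$. By subharmonicity of the logarithm of the modulus they are at most $C\|v_\pm\|$ inside a smaller circle. So the solutions given by the two columns of \eqref{Psi} at $k=i\kappa_j$ are bounded by $C|e^{\pm i\theta}|$.

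Both solutions are eigenfunctions, and the Lax evolution conserves their $L^2$ norms. At $t=0$ these norms are bounded below along the approximating sequence, since $a_\pm\to1$ and $a_\pm\rho_\pm\to0$ uniformly as $x\to\pm\infty$. Passing to the limit, we obtain
\[
|e_j(x,t)|\le C\exp\bigl(-\kappa_j|x-4\kappa_j^2t|+|M(x,t)|/2\kappa_j\bigr).
\]
Also $\kappa_j^2\le-\int qe_j^2\le\|q_0\|\,|e_j(x_j(t),t)|$. Together with \eqref{M} this gives the first claim.

The $e_j$ are bounded in $H^1$. Hence $\mathbb L_{v_j}$ has the eigenvalue $-\kappa_j^2$, with an eigenfunction whose modulus is maximal at $0$. Keller's inequality \cite{Kel,CFL} states that $\|v\|^2\ge\frac{16}3\kappa^3$ if $\mathbb L_v$ has the eigenvalue $-\kappa^2$, with equality only for the translates of $-2\kappa^2\sech^2\kappa x$. The position of the maximum fixes the translate.
\end{proof}

If $q_0\in L^1\cap L^2$, we put $c_\pm=\int_{\R_\pm}q_0$ and
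\[
a_\pm^\circ(x,t,k)=a_\pm\exp\Bigl(\frac i{2k}(c_\pm\mp M)\Bigr),
\]
which agrees with Section \ref{S2} for Schwartz solutions. Multiplying the columns of \eqref{Psi} by $e^{ic_\pm/2k}$ gives
\[
\Psi_+^\circ=e^{i\varphi}a_+^\circ(1,\rho_+)^T,\qquad\Psi_-^\circ=e^{-i\varphi}a_-^\circ(\rho_-,1)^T,\qquad\varphi=kx+4k^3t .
\]
At $t=0$ these are continuous up to $k>0$. The right and left reflection coefficients $r$ and $l$ are defined there by
\begin{equation}\label{scat}
\Psi_-^\circ/a^\circ=\sigma_1\overline{\Psi_+^\circ}+r\Psi_+^\circ,\qquad\Psi_+^\circ/a^\circ=\sigma_1\overline{\Psi_-^\circ}+l\Psi_-^\circ .
\end{equation}
These relations are preserved by every matrix that commutes with $\Psi\mapsto\sigma_1\overline\Psi$.

\section{The scaling limit at a stationary point}\label{S4}

\begin{definition}
A point $k_0>0$ is regular if $F$, $F_\pm(0,0,\cdot)$ and $\rho_\pm(0,0,\cdot)$ have finite nontangential limits at $k=k_0$, and these limits satisfy \eqref{unit}.
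\end{definition}

Almost every $k_0>0$ is regular. Let $w(X)=\pi^{-1}(1+X^2)^{-1}$ and
\[
\mathcal E(x,t)=t\int_\R q(x+\sqrt t\,X,t)^2\,w(X)\,dX .
\]
In this section we fix a regular $k_0$ and a sequence $t_n\to\infty$, and put
\begin{gather*}
p=24k_0,\qquad\eps_n=t_n^{-1/2},\qquad x_n=-12k_0^2t_n,\qquad u_n(X)=\eps_n^{-1}q(x_n+X/\eps_n,t_n),\\
\alpha_n(X)=\frac{k_0X}{\eps_n}-\frac1{2k_0}\int_0^Xu_n,\qquad U_n=\frac{u_ne^{-2i\alpha_n}}{2ik_0}.
\end{gather*}
Thus $\mathcal E(x_n,t_n)$ is the square of the norm of $u_n$ in $L^2(w\,dX)$.

\begin{theorem}[Scaling limit]\label{limit}
Suppose that $\mathcal E(x_n,t_n)$ is bounded. Then along a subsequence $b=\lim\eps_nM(x_n,t_n)/2k_0^2$ exists and, weakly in $L^2(w\,dX)$,
\[
U_n\rightharpoonup\beta\,e^{-i(X^2+2bX)/p},\qquad\text{where }p|\beta|^2=2\nu(k_0).
\]
\end{theorem}

\begin{proof}
By \eqref{M} we may assume that $b$ exists, and also that $U_n\rightharpoonup U$. We pass to further subsequences without comment. All functions are evaluated at $x=x_n+X/\eps_n$, $t=t_n$ and $k=k_0+\eps_n\zeta$.

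\emph{Step 1: the limit in the upper half plane.} Fix $X$. By \eqref{disc}, $\limsup|\rho_\pm|\le1$ for $\zeta\in\C^+$. By \eqref{rho} and Cauchy-Schwarz, $\limsup|\rho_\pm|\le C_X(\im\zeta)^{-1/2}$ for $\im\zeta\ge1$. So $e^{\pm2i\alpha_n}\rho_\pm$ converge to analytic functions $S_\pm(\zeta)$ on $\C^+$, with $|S_\pm|<1$ and $S_\pm\to0$ as $\im\zeta\to\infty$.

In particular $\Lambda$ stays bounded at $\zeta=i\eta_0$ if $\eta_0$ is large. Since $F$ has a finite nontangential limit, \eqref{cut} shows that the nonnegative quantities $\im F_\pm$ stay bounded at that point. Hence, after subtracting real constants, the $F_\pm$ form normal families on $\C^+$. By \eqref{abound}, $F_\pm=O(\eps_n^{-1/2})$, so $\log a_\pm=F_\pm/ik_0+o(1)$. Finally,
\[
\theta=\theta|_{\zeta=0}+\tfrac p2\zeta^2+(X+b)\zeta+o(1),
\]
and $\theta|_{\zeta=0}$ is real. Therefore $e^{-i\alpha_n\sigma_3}\boldsymbol\Psi$ converges on $\C^+$ to
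\begin{equation}\label{fact}
Y=\begin{pmatrix}1&S_-\\S_+&1\end{pmatrix}\begin{pmatrix}E_+&0\\0&E_-\end{pmatrix},\qquad E_\pm=e^{\pm i(p\zeta^2/2+(X+b)\zeta)-iH_\pm(\zeta)},
\end{equation}
where $H_\pm$ are analytic and $\im H_\pm\ge0$. Moreover $\det Y=a(k_0)$.

\emph{Step 2: the limit is entire.} Let $T_n(\zeta)=T(x_n,t_n,k_0+\eps_n\zeta)$. The sum in \eqref{Tbound} is a Poisson integral of a positive measure, and it is bounded at $\zeta=i\eta_0$. So its area integral over any half disk $\{|\zeta|<K,\ \im\zeta>0\}$ is bounded uniformly in $n$. By \eqref{sym} and subharmonicity, $T_n$ is locally bounded on $\C$. It thus converges to an entire matrix $T_\infty(\zeta)$ satisfying \eqref{sym}.

By \eqref{sys}, $e^{-i\alpha_n\sigma_3}\boldsymbol\Psi$ solves a linear system in $X$ whose coefficient is
\[
\begin{pmatrix}i\zeta&U_n\\\overline{U_n}&-i\zeta\end{pmatrix}+O(\eps_n|\zeta||u_n|).
\]
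These coefficients converge weakly in $L^2_{loc}$. By the Arzel\`a-Ascoli theorem the transfer matrices from $0$ to $X$ converge locally uniformly to the transfer matrix $\mathcal T(X,\zeta)$ of
\begin{equation}\label{dirac}
\partial_XY=(i\zeta\sigma_3+\mathbf U)Y,\qquad\mathbf U=\begin{pmatrix}0&U\\\overline U&0\end{pmatrix}.
\end{equation}
So for every $X$ the matrix \eqref{fact} is the restriction to $\C^+$ of the entire function
\begin{equation}\label{Y}
Y(X,\zeta)=\mathcal T(X,\zeta)\,T_\infty(\zeta)\,\boldsymbol\Psi(0,0,k_0).
\end{equation}

\emph{Step 3: a differential equation in $\zeta$.} Let $\mathbf B=\partial_\zeta Y\,Y^{-1}$. By \eqref{Y}, $\mathbf B$ is entire and traceless, and $\overline{\mathbf B(\bar\zeta)}=\sigma_1\mathbf B(\zeta)\sigma_1$. If $\mathbf S$ is the first factor in \eqref{fact}, then on $\C^+$
\[
\mathbf B=\mathbf S'\mathbf S^{-1}+\mathbf S\operatorname{diag}(E_+'/E_+,\,E_-'/E_-)\,\mathbf S^{-1}.
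\]
By the Schwarz-Pick lemma, $|S_\pm'|$, $|H_\pm'|$ and $(1-|S_\pm|)^{-1}$ are bounded by $C(1+|\zeta|)^N(\im\zeta)^{-N}$ for some $N$. So $\mathbf B$ obeys a bound of the same form in both half planes. Averaging $\log\|\mathbf B\|$ over unit disks shows that $\mathbf B$ is a polynomial in $\zeta$. As $\zeta\to i\infty$ we have $\mathbf S\to1$, $\mathbf S'\to0$ and $H_\pm'=O(1)$. Hence
\[
\mathbf B=ip\zeta\sigma_3+\mathbf B_0(X).
\]

From \eqref{dirac}, $\partial_X\mathbf B=i\sigma_3+[i\zeta\sigma_3+\mathbf U,\mathbf B]$. The terms linear in $\zeta$ give $\mathbf B_0=id(X)\sigma_3+p\mathbf U$, and $d$ is real by symmetry. The constant terms give $d'=1$ and $pU'=-2idU$. Thus
\[
U=\beta e^{-i(X^2+2d(0)X)/p}.
\]
At $X=0$, the upper left entry of $\partial_\zeta Y=\mathbf BY$ reads $b-H_+'=d(0)-ip\beta S_+$. Since $\det Y$ is constant, $\im(H_++H_-)$ is bounded as $\zeta\to i\infty$, and therefore $H_+'\to0$. It follows that $d(0)=b$.

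\emph{Step 4: the amplitude.} Put $X=0$, $s=\zeta+b/p$ and $\gamma=p|\beta|^2/2$. The columns of $Y$ solve
\begin{equation}\label{weber}
\partial_sy=p\begin{pmatrix}is&\beta\\\bar\beta&-is\end{pmatrix}y .
\end{equation}
Let $\omega=\sqrt{2p}\,e^{-i\pi/4}s$. The parabolic cylinder functions satisfy
\[
D_\lambda'+\tfrac\omega2D_\lambda=\lambda D_{\lambda-1},\qquad D_\lambda'-\tfrac\omega2D_\lambda=-D_{\lambda+1},
\]
and $D_\lambda(\omega)\sim\omega^\lambda e^{-\omega^2/4}$ for $|\arg\omega|<3\pi/4$ \cite[\S16.5--16.6]{WW}. So
\[
\mathcal D(s)=\Bigl(D_{-i\gamma}(\omega),\ \sqrt{p/2}\,e^{-3\pi i/4}\,\bar\beta\,D_{-i\gamma-1}(\omega)\Bigr)^T
\]
solves \eqref{weber} and decays on the ray $\arg s=\pi/4$. Since determinants of solutions are constant, every solution that decays on this ray is a multiple of $\mathcal D$. By \eqref{fact} the first column of $Y$ decays there, so it equals $C_+\mathcal D$.

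For real $s$ we have $|Y_{11}|^2-|Y_{21}|^2=1$, by \eqref{Y} and \eqref{unit}. Letting $s\to+\infty$ gives $|C_+|=e^{\pi\gamma/4}$. Therefore
\[
|E_+e^{-ips^2/2}|\to e^{\pi\gamma/2}\qquad\text{as }s\to i\infty .
\]
For the second column, the vector $(\overline{Y_{22}(-\bar s)},\,-\overline{Y_{12}(-\bar s)})^T$ also solves \eqref{weber}, decays on the same ray, and has the same normalization. So it equals $C_-\mathcal D$ with $|C_-|=|C_+|$, and $|E_-e^{ips^2/2}|\to e^{\pi\gamma/2}$. Thus $e^{\pi\gamma}=|\det Y|=|a(k_0)|=e^{\pi\nu(k_0)}$.
\end{proof}

We write $A(k)=\sqrt{4k\nu(k)/3}$. We put $\Omega(x,t)=16(-x/12t)^{3/2}t$ for $x<0$ and $\Omega=0$ for $x\ge0$.

\begin{corollary}\label{cor}
Let $k_0$ be regular. Then
\begin{enumerate}
\item[(1)] $\liminf_{t\to\infty}\mathcal E(-12k_0^2t,t)\ge A(k_0)^2/2$.
\item[(2)] If $\mathcal E(x_n,t_n)\to A(k_0)^2/2$, then $u_n\rightharpoonup0$ in $L^2(w\,dX)$.
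\item[(3)] If in addition $M(x_n,t_n)=o(\sqrt{t_n})$, then along any subsequence as in Theorem \ref{limit}, in the norm of $L^2(w\,dX)$,
\[
u_n(X)-A(k_0)\sin\bigl(\Omega(x_n+X/\eps_n,t_n)-16k_0^3t_n-\arg\beta\bigr)\to0 .
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Take a subsequence as in Theorem \ref{limit} along which $\int_0^Xu_n$ converges locally uniformly. Let $\tilde u_n=2\re(2ik_0Ue^{2i\alpha_n})$. In $L^2(w\,dX)$ we have $\langle u_n,\tilde u_n\rangle\to8k_0^2|\beta|^2=A(k_0)^2/2$. By the Riemann-Lebesgue lemma, $\|\tilde u_n\|^2$ has the same limit and $\tilde u_n\rightharpoonup0$. So
\[
\|u_n-\tilde u_n\|^2=\mathcal E(x_n,t_n)-A(k_0)^2/2+o(1).
\]
This gives (1) and (2). In case (3) we have $b=0$ and, by (2), $\int_0^Xu_n\to0$. It remains to note that
\[
\Omega(x_n+X/\eps_n,t_n)=16k_0^3t_n-2k_0X/\eps_n+X^2/p+o(1).\qedhere
\]
\end{proof}

\begin{lemma}\label{arg}
In Theorem \ref{limit} assume also that $q_0\in L^1$, $b=0$ and $\nu=\nu(k_0)>0$. Then, modulo $2\pi$,
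\[
\begin{split}
\arg\beta={}&\frac\pi4+\arg r(k_0)-\arg\Gamma(1+i\nu)\\
&+\lim_{\eta\to\infty}\lim_{n\to\infty}\Bigl(2\arg a_+^\circ(x_n,t_n,k_0+i\eta\eps_n)-16k_0^3t_n+\nu\log(48k_0\eta^2)\Bigr).
\end{split}
\]
\end{lemma}

\begin{proof}
The limit of $\Psi_+^\circ$ at $X=0$ is $C^\circ\mathcal D$, where $C^\circ=C_+e^{ic_+/2k_0}$. We have $\varphi=-8k_0^3t_n+p\zeta^2/2+o(1)$. The asymptotics of $D_{-i\nu}$ at $\zeta=i\eta$ therefore show that the double limit equals $2\arg C^\circ$.

By \eqref{Y}, the first relation in \eqref{scat} holds for the limits at $\zeta=0$. By Step 4 its left side is a multiple of $(-\overline{\mathcal D_2},\overline{\mathcal D_1})^T$. Multiplying by the row $(\overline{\mathcal D_1},\overline{\mathcal D_2})$ gives, at $s=0$,
\[
rC^\circ\bigl(|\mathcal D_1|^2+|\mathcal D_2|^2\bigr)=-2\,\overline{C^\circ\mathcal D_1\mathcal D_2}.
\]
From $D_\lambda(0)=2^{\lambda/2}\sqrt\pi/\Gamma(\frac{1-\lambda}2)$ and the duplication formula,
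\[
D_{-i\nu}(0)D_{-i\nu-1}(0)=\sqrt{\pi/2}\,/\,\Gamma(1+i\nu).
\]
Comparing arguments proves the claim.
\end{proof}

\section{Summable initial profiles}\label{S5}

Here $q_0\in L^1\cap L^2$. To use Lemma \ref{arg} we must know how $\mu$ is shared between the two halves of the solution. We begin with low energies.

\begin{lemma}\label{low}
As $\delta\to0$, $\int_{|\lambda|\le\delta}|\lambda|^{-1}d\mu_\pm\to0$, uniformly in $(x,t)$ and in $q_0$ from a compact subset of $L^1\cap L^2$. Moreover,
\begin{equation}\label{a0}
\tfrac12(c_\pm\mp M)=\int\frac{d\mu_\pm}\lambda,\qquad\log a_\pm^\circ(x,t,k)=\frac ki\int\frac{d\mu_\pm(\lambda)}{\lambda(\lambda-k^2)} .
\end{equation}
\end{lemma}

\begin{proof}
For a potential $v$ put $I_\delta(v)=\int_0^\delta\im F(iy)\,dy/y$. Then
\[
I_\delta\ge\frac\pi4\int_{|\lambda|\le\delta}\frac{d\mu}{|\lambda|},\qquad I_\infty=\frac\pi2\int\frac{d\mu}{|\lambda|}.
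\]
For compactly supported $v$, \eqref{PJ} says that $\frac12\int v=\int\lambda^{-1}d\mu$. The Lieb-Thirring bound $\sum\kappa_j\le\frac12\int|v|$ \cite{HLT} then gives $I_\infty(v)\le C\int|v|$. By Fatou's lemma this bound holds on $L^1\cap L^2$.

By \eqref{rho}, the $\rho_\pm$ are small at a point $z=iy_0$ that depends only on $\|v\|$. The Schwarz-Pick lemma, applied to the Herglotz functions in \eqref{prod}, gives $|\Lambda|\le C\log(1/y)$ at $z=iy$ for $y\le1/2$. So by \eqref{cut},
\begin{equation}\label{Icut}
|I_\delta(v)-I_\delta(v_+)-I_\delta(v_-)|\le C\sqrt\delta\log(1/\delta).
\end{equation}
If $v$ is supported in $[-N,N]$, then the number of eigenvalues, and $|ka^\circ(k)|$ for real $|k|\le1$, are bounded in terms of $N$ and $\int|v|$. By \eqref{mu}, $I_\delta(v)\le C_N\sqrt\delta\log(1/\delta)$. Cutting at $\pm N$, we conclude that $I_\delta(v)\to0$ uniformly on compact subsets of $L^1\cap L^2$.

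Since $F$ is conserved, \eqref{Icut} with $v=q(\cdot,t)$ now proves the first claim. The uniformity lets us extend $\frac12\int v=\int\lambda^{-1}d\mu$ to $L^1\cap L^2$. This is the first identity in \eqref{a0} for Schwartz solutions, and the uniformity lets us pass to the limit once more. The second identity follows from the first.
\end{proof}

The next lemma says that little of the wave number $s$ remains on the wrong side of the point $x=-12k_0^2t$. Put
\[
\tau_t(s)=|\rho_+(\sqrt t,0,s)|^2+|\rho_-(-\sqrt t,0,s)|^2,\qquad\Delta=\mu_+(x,t)-1_{\lambda<k_0^2}\,\mu .
\]

\begin{lemma}\label{side}
Let $I\subset I'\subset(0,\infty)$ be compact intervals, with $I$ in the interior of $I'$, and let $k_0\in I$. Let $t$ be large, $\eps=t^{-1/2}$, $x=-12k_0^2t$, $\mathcal E(x,t)\le\mathcal E_0$, and $h\ge C_0\eps$. Suppose that $\chi$ is smooth, supported in $I\cap\{h\le|s-k_0|\le4h\}$, and $|\chi^{(j)}|\le h^{-j}$ for $0\le j\le8$. Then
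\[
\Bigl|\int_0^\infty\chi(\sqrt\lambda)\,d\Delta(\lambda)\Bigr|\le C\sqrt{\eps h}+C\int_{I'\cap\{h/2\le|s-k_0|\le8h\}}\tau_t(s)\,ds .
\]
The constants depend only on $q_0$, $I$, $I'$ and $\mathcal E_0$.
\end{lemma}

\begin{proof}
All constants below are uniform along Schwartz approximations of $q_0$ in $L^1\cap L^2$, and both sides converge along them. So we may assume that $q_0$ is a Schwartz function. We may also assume that $\chi$ is supported on one side of $k_0$. Choose $\chi_1\ge|\chi|$, supported on the same side and in the set appearing on the right, with $|\chi_1^{(j)}|\le Ch^{-j}$. We work in the box
\[
\re k\in\operatorname{supp}\chi_1,\qquad0<y=\im k\le h/2 .
\]

Call a function $g$ \emph{negligible} if it is analytic in the box, continuous up to the real line, and $|g|\le C(\eps/y)^{1/2}(1+\eps/y)^6$. The function $\chi_1$ has an extension $\tilde\chi_1$, vanishing for $y\ge h/2$, with $|\bar\partial\tilde\chi_1|\le Ch^{-1}(y/h)^7$. By Stokes' formula,
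\begin{equation}\label{dbar}
\Bigl|\int\chi_1g\,ds\Bigr|\le C\sqrt{\eps h}\qquad\text{for negligible }g,
\end{equation}
and the same holds for $\chi$.

By \eqref{disc} and \eqref{rho}, $|\rho_\pm|\le C(\eps/y)^{1/2}$. So the $\rho_\pm$ are small for $y\ge C_1\eps$. For smaller $y$ we apply the Schwarz-Pick lemma to the three Herglotz functions in \eqref{prod}, and get
\[
|1-\rho_+\rho_-|^{-1}\le C(1+\eps/y)^3 .
\]
By \eqref{abound} and Lemma \ref{low}, $|a_\pm^\circ|\ge c>0$. Also $|a^\circ|\le C$ because $q_0\in L^1$. So \eqref{prod} gives $|a_\pm^\circ|\le C(1+\eps/y)^3$. Consequently the functions
\[
\Lambda,\qquad\frac{\rho_+\rho_-}{1-\rho_+\rho_-},\qquad(a_\pm^\circ)^2\rho_\pm
\]
are negligible.

Suppose that the support lies to the right of $k_0$, and put $B=a_+^\circ\rho_+$. The first component of the first relation in \eqref{scat} reads
\begin{equation}\label{B}
\overline B=a_-^\circ\rho_-/a^\circ-re^{2i\varphi}a_+^\circ .
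\end{equation}
Using \eqref{B} at the space-time point $(\sqrt t,0)$, we find that $|r-\tilde r|=|\rho_+(\sqrt t,0,k)|$ on the real line, where
\[
\tilde r=e^{-2ik\sqrt t}\,\frac{\rho_-}{(a_+^\circ)^2(1-\rho_+\rho_-)}\bigg|_{(\sqrt t,0)} .
\]
By \eqref{rho}, $\rho_+(\sqrt t,0,k)$ is uniformly small in the closed box when $t$ is large. So $|r-\tilde r|\le\frac14$ on $I'$, and $|\tilde r|\le Ce^{2y\sqrt t}$ in the box. Moreover,
\[
\im\varphi=12ty\bigl((\re k)^2-k_0^2-y^2/3\bigr)\ge6k_0thy\ge y\sqrt t
\]
if $C_0$ is large. Thus $\tilde re^{2i\varphi}$ is bounded in the box.

Now multiply \eqref{B}, taken at $(x,t)$, by $B$:
\[
|B|^2=\frac{\rho_+\rho_-}{1-\rho_+\rho_-}-\tilde re^{2i\varphi}(a_+^\circ)^2\rho_+-(r-\tilde r)e^{2i\varphi}a_+^\circ B .
\]
The first two terms are negligible. Since $|a_+^\circ|^2=1+|B|^2$, the third is at most $\tau_t+\frac12|B|^2$ in modulus. By \eqref{dbar},
\[
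\int\chi_1\log|a_+|\,ds\le\frac12\int\chi_1|B|^2ds\le C\sqrt{\eps h}+\int\chi_1\tau_t\,ds .
\]
This is the claim, since $d\Delta=\frac2\pi s^2\log|a_+|\,ds$ for $s=\sqrt\lambda>k_0$.

If the support lies to the left of $k_0$, then $-\im\varphi\ge6k_0thy$. The second relation in \eqref{scat} gives the same bound for $\int\chi_1\log|a_-|\,ds$. In this region
\[
d\Delta=-\tfrac2\pi s^2\bigl(\log|a_-|+\re\Lambda\bigr)ds
\]
by \eqref{cut}, and $\Lambda$ is negligible.
\end{proof}

\section{Main Results}\label{S6}

As in the Introduction, $k=\sqrt{-x/12t}$ for $x<0$. We regard $A$ also as a function of $\xi=x/t=-12k^2$, equal to zero for $\xi\ge0$. Put
\[
Q_J(x,t)=-\sum_{j\le J}2\kappa_j^2\sech^2\kappa_j(x-x_j(t)),
\]
where $x_j(t)=4\kappa_j^2t+O(t^{1/2})$ is given by Lemma \ref{sol}.

\begin{theorem}[Main Theorem]\label{T1}
Let $q_0$ satisfy Hypothesis \ref{H1}. There are integers $J(t)$, increasing to the number (finite or infinite) of negative eigenvalues, and a real function $\phi(x,t)$, Lipschitz in $x$, such that
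\[
\sup_x|\partial_x\phi(x,t)|=o(t^{-1/2})
\]
and
\begin{equation}\label{conv}
\lim_{t\to\infty}\Bigl\|q(\cdot,t)-Q_{J(t)}(\cdot,t)-t^{-1/2}A(k)\sin(16k^3t+\phi)\Bigr\|_{L^2(\R)}=0 .
\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1: counting the mass.} The measures $t\,q(\xi t,t)^2d\xi$ and $\mathcal E(\xi t,t)\,d\xi$ have mass $\|q_0\|^2$. The second is the Poisson average of the first at scale $t^{-1/2}$, so they have the same vague limit points. Take $t_n\to\infty$ along which they converge and all the weak limits $v_j$ of Lemma \ref{sol} exist. By Corollary \ref{cor}(1) and Fatou's lemma, the limit measure is at least
\[
\tfrac12A^2\,d\xi+\sum_j\|v_j\|^2\delta_{4\kappa_j^2}.
\]
But $\int\frac12A^2d\xi=16\int_0^\infty k^2\nu\,dk$ and $\|v_j\|^2\ge\frac{16}3\kappa_j^3$. By \eqref{mass}, this lower bound already has mass at least $\|q_0\|^2$. So equality holds throughout, and no mass escapes to infinity. Since the sequence was arbitrary, as $t\to\infty$ we have
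\begin{equation}\label{dist}
t\,q(\xi t,t)^2d\xi\to\tfrac12A^2d\xi+\tfrac{16}3\sum_j\kappa_j^3\,\delta_{4\kappa_j^2}
\end{equation}
against bounded continuous functions, and $q(\cdot+x_j(t),t)\rightharpoonup-2\kappa_j^2\sech^2\kappa_jx$. The $j$th soliton has squared norm $\frac{16}3\kappa_j^3$, and the solitons separate. Therefore
\begin{equation}\label{right}
\|q(\cdot,t)1_{x>0}-Q_J(\cdot,t)\|^2\to\tfrac{16}3\sum_{j>J}\kappa_j^3 .
\end{equation}
Moreover $\int_{\xi<0}\mathcal E\,d\xi\to\int\frac12A^2d\xi$. With Corollary \ref{cor}(1) this gives
\begin{equation}\label{L1}
\mathcal E(\xi t,t)\to\tfrac12A^2\quad\text{in }L^1(\R_-,d\xi).
\end{equation}

\emph{Step 2: the low frequencies.} By \eqref{L1}, every sequence $t_n\to\infty$ has a subsequence along which $\mathcal E(\xi t_n,t_n)\to A^2/2$ for a.e. $\xi<0$. We call such a subsequence good. Along it, by Corollary \ref{cor}(2),
\[
\bar u(\xi,t)=\sqrt t\int_0^1q(\xi t+\sqrt tX,t)\,dX\to0\qquad\text{for a.e. }\xi<0.
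\]
Since $\bar u$ is bounded in $L^2(d\xi)$, it tends to zero in $L^1$ on bounded subintervals of $\R_-$. We also have
\[
\int_s^xq(\cdot,t)=\sqrt t\int_{s/t}^{x/t}\bar u\,d\xi+O(t^{1/4}),\qquad\int_s^0q_0=o(|s|^{1/2})\ \text{ as }s\to-\infty.
\]
So \eqref{M} improves to $M(\xi t,t)=o(\sqrt t)$ for every $\xi<0$. Hence Corollary \ref{cor}(3) applies along good sequences for a.e. $\xi<0$.

\emph{Step 3: the radiation.} Write $x=\xi t$ and $x'=x+\sqrt tX$, and put
\[
c(x,t)=2i\sqrt t\int_\R q(x',t)\,e^{-i\Omega(x',t)}w(X)\,dX .
\]
In the situation of Corollary \ref{cor}(3), for each fixed $X$,
\begin{equation}\label{c}
c(x_n+X/\eps_n,t_n)=A(k_0)\exp(-16ik_0^3t_n-i\arg\beta)+o(1).
\end{equation}
Fix $K\ge1$. Along a good sequence, for a.e. $\xi<0$, the three quantities
\[
\int_0^K\bigl|\sqrt t\,q(x',t)-\im\bigl(c(x,t)e^{i\Omega(x',t)}\bigr)\bigr|^2dX,\qquad\int_0^K|c(x',t)-c(x,t)|^2dX,
\]
and $\bigl||c(x,t)|-A\bigr|^2$ tend to zero. Indeed, every subsequence has a further subsequence along which Corollary \ref{cor}(3) and \eqref{c} hold. All three are bounded by $C_K(\mathcal E+A^2)$. By \eqref{L1} they tend to zero in $L^1(\R_-,d\xi)$ as $t\to\infty$. The first two give
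\begin{equation}\label{left}
\bigl\|q(\cdot,t)-t^{-1/2}\im(ce^{i\Omega})\bigr\|_{L^2(\R_-)}\to0 .
\end{equation}
The first and the third, with the continuity of translations in $L^2$, give
\[
\frac1K\int_{\R_-}\int_0^K\bigl|\sqrt t\,q(x',t)-A(x'/t)\sin\bigl(\Omega(x',t)+\arg c(x,t)\bigr)\bigr|^2dX\,d\xi\to0 .
\]
This remains true if $K=K(t)\to\infty$ slowly enough.

Cover $\R_-$ by consecutive intervals of length $K\sqrt t$, and on each of them let $\phi\in[0,2\pi)$ be the argument of $c$ at the left endpoint. The last display is the average, over the offset of the partition, of the squared $L^2$ error on these intervals. So for a suitable offset
\[
\|q(\cdot,t)-t^{-1/2}A\sin(\Omega+\phi)\|_{L^2(\R_-)}\to0 .
\]
Replace each jump of $\phi$ by linear interpolation over an interval of length $\sqrt{Kt}$. Then $|\partial_x\phi|\le2\pi(Kt)^{-1/2}$. The change affects a set of density $K^{-1/2}$ on a vanishing scale in $\xi$, so it costs $o(1)$ in $L^2$. Together with \eqref{right}, this proves \eqref{conv} for any $J(t)$ that increases slowly enough.
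\end{proof}

\begin{theorem}[The phase]\label{T2}
Under Hypothesis \ref{H2}, \eqref{conv} holds with $\phi$ replaced by the function $\phi_0(k,t)$ of \eqref{phase}.
\end{theorem}

\begin{proof}
By \eqref{left} and \eqref{L1}, it suffices to show that every good sequence has a subsequence along which $c-Ae^{i\phi_0}\to0$ for a.e. $\xi<0$. By \eqref{planch} and Hypothesis \ref{H2}, for each compact interval $I'\subset(0,\infty)$,
\[
\int_{I'}\int_{I'}\frac{\tau_t(s)\,ds\,dk_0}{|s-k_0|+t^{-1/2}}\le C\log t\int_{|x|>\sqrt t}q_0^2\to0 .
\]
So we may assume that, for a.e. $k_0$ and every $I'$,
\begin{equation}\label{tau}
\int_{I'}\frac{\tau_{t_n}(s)\,ds}{|s-k_0|+\eps_n}\to0 .
\end{equation}
Fix such a $k_0$, regular and with $\mathcal E(x_n,t_n)\to A^2/2$. If $\nu(k_0)=0$, there is nothing to prove. Otherwise, let $\mu_\pm$ and $\Delta$ refer to the point $(x_n,t_n)$.

We first show that $\Delta\to0$ vaguely. By \eqref{rho}, $\rho_\pm\to0$ for each fixed $k\in\mathcal Q$, so $\mu_++\mu_-\to\mu$ by \eqref{cut}. Lemma \ref{side} with fixed $h$ shows that $\mu_+\to0$ on $(k_0^2,\infty)$. Hence every limit point of $\mu_-$ is at least $1_{\lambda>k_0^2}\mu$. By \eqref{mass} and \eqref{dist},
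\[
\mu_-(\R)=\frac18\int_{x<x_n}q(x,t_n)^2dx\to\mu((k_0^2,\infty)).
\]
So $\mu_-\to1_{\lambda>k_0^2}\mu$, which proves the claim.

If $\mu_+$ is replaced by $1_{\lambda<k_0^2}\mu$ in \eqref{a0}, then $a_+^\circ$ becomes
\[
\delta(k)=\exp\Bigl(\frac1i\int_{-k_0}^{k_0}\frac{\nu(s)\,ds}{s-k}\Bigr)\prod_j\frac{k-i\kappa_j}{k+i\kappa_j}.
\]
We estimate
\[
\log\frac{a_+^\circ}\delta=\frac ki\int\frac{d\Delta(\lambda)}{\lambda(\lambda-k^2)}\qquad\text{at }k=k_0+i\eta\eps_n,
\]
for fixed large $\eta$. Use a smooth dyadic partition of unity in $|s-k_0|$, where $s=\sqrt\lambda$. There are three regions.

\begin{itemize}
\item In the region $|s-k_0|\le2\sqrt\eta\,\eps_n$, the measure $|\Delta|\le\mu_++\mu$ has mass $O(\sqrt\eta\,\eps_n)$. This is because $\im F_+\le\im F+O(1)=O(1)$ at $k_0+i\sqrt\eta\,\eps_n$. The contribution is $O(\eta^{-1/2})$.
\item On a dyadic piece of size $h$, with $\sqrt\eta\,\eps_n\le h\le k_0/8$, the integrand is $Ch^{-1}$ times a function as in Lemma \ref{side}. By that lemma and \eqref{tau}, these pieces contribute $O(\eta^{-1/4})+o(1)$ in total.
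\item The rest, including $\lambda\le0$, contributes $o(1)$. This follows from the vague convergence, Lemma \ref{low}, and the boundedness of the total masses.
\end{itemize}

Thus $a_+^\circ$ may be replaced by $\delta$ in Lemma \ref{arg}. Since $\nu$ is integrable, and continuous at $k_0$,
\[
\arg\delta(k_0+i\eta\eps_n)+\nu(k_0)\log\eta=\int_{-k_0}^{k_0}\frac{(k_0-s)\,\nu(s)\,ds}{(k_0-s)^2+\eps_n^2}-2\sum_j\arctan\frac{\kappa_j}{k_0}+o(1)
\]
as $n\to\infty$. So Lemma \ref{arg} gives $-16k_0^3t_n-\arg\beta=\phi_0(k_0,t_n)+o(1)$ modulo $2\pi$, along every subsequence as in Theorem \ref{limit}. By \eqref{c} the proof is complete.
\end{proof}

\begin{theorem}[Sharpness]\label{T3}
There is a function $q_0\ge0$, belonging to $L^1(\R)$ and to every Sobolev space $H^m(\R)$, such that $\int_{|x|>L}q_0^2=O(1/\log L)$ and \eqref{conv} fails for $\phi=\phi_0$.
\end{theorem}

\begin{proof}
Fix $g\in C_0^\infty(0,1)$ with $g\ge0$ and $g\ne0$. Let $h_0=1$, $L_0=0$, and for $n\ge1$ let $h_n=(\log t_n)^{-1/2}$ and $L_n=t_n^2$. Put
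\[
q_0=\sum_{j\ge0}h_j\,g(\cdot+L_j),\qquad q_0^{(n)}=\sum_{j<n}h_j\,g(\cdot+L_j).
\]
We choose $t_n$ inductively, so large that $L_n\ge2L_{n-1}+2$, $h_n\le h_{n-1}/(n+1)$, and the error in Theorem \ref{T2} for $q_0^{(n)}$ at time $t_n$ is at most $1/n$. Then $q_0$ has the stated properties, and none of these potentials has negative eigenvalues. Fix a compact interval $I\subset(0,\infty)$ on which $\nu>0$.

\emph{The solutions are close.} Let $W=q-q^{(n)}$ and $V=q+q^{(n)}$. By the conservation laws, $V$ is bounded in $H^2$, uniformly in $n$ and $t$. With $\varrho=(1+e^{-x-L_n/2})^{-1}$, Kato's weighted estimate \cite{Kato} reads
\[
\frac d{dt}\int\varrho W^2=-3\int\varrho'W_x^2+\int(\varrho'''+3\varrho V_x-3\varrho'V)W^2\le C\int\varrho W^2 .
\]
Hence $\int_{x>-L_n/2}W(x,t_n)^2dx\le Ce^{Ct_n-L_n/2}\to0$.

\emph{The predicted phases are not.} Since $q_0^{(n)}\to q_0$ in $L^1$, we have $r^{(n)}\to r$ locally uniformly on $(0,\infty)$. By \eqref{PJ}, which extends to $L^1\cap L^2$ by Lemma \ref{low}, and Scheff\'e's lemma, $\nu^{(n)}\to\nu$ in $L^1(\R)$. So, up to $o(1)$, the difference $\phi_0-\phi_0^{(n)}$ at $t=t_n$ and $k\in I$ comes only from the integral in \eqref{phase}, smoothly cut off to a neighborhood of $I$.

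Cut $q_0$ at $x=-L_n+1$. By \eqref{cut}, $\pi(\nu-\nu^{(n)})=\log|a_-|+\re\Lambda$. By \eqref{ric} and \eqref{unit},
\[
\frac1\pi\log|a_-(s)|=h_n^2\bigl(G(s)+o(1)\bigr),\qquad G(s)=\frac1{8\pi s^2}\Bigl|\int g(x)e^{-2isx}dx\Bigr|^2 .
\]
This term contributes $-h_n^2(G(k)+o(1))\log t_n=-G(k)+o(1)$. By \eqref{rho}, $|\Lambda|\le Ce^{-L_n\im k}$ near $I$, so $\Lambda$ has a primitive that is $O(1/L_n)$ on the real line. The kernel in \eqref{phase} has total variation $O(\sqrt{t_n})$. Integrating by parts, we see that $\Lambda$ contributes $o(1)$. Thus $\phi_0-\phi_0^{(n)}\to-G$ uniformly on $I$, modulo $2\pi$.

If \eqref{conv} held for $q_0$ with $\phi_0$, it would follow that
\[
\int_IA^2\sin^2(G/2)\,\cos^2(16k^3t_n+\phi_0+G/2)\,dk\to0 .
\]
On $I$, $\phi_0$ is the sum of a continuous function independent of $t$ and a function whose derivative in $k$ is $O(\sqrt t)$. So the squared cosine tends weakly to $1/2$, and $\sin(G/2)=0$ on $I$. This is impossible, because $G$ is real analytic and not constant.
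\end{proof}

We end with some comments.

\begin{remark}
The amplitude in \eqref{main} depends only on the transmission probability in \eqref{nu}. Embedded eigenvalues and singular continuous spectrum are allowed. They do not appear in the amplitude, and by \eqref{dist} they carry no $L^2$ mass.
\end{remark}

\begin{remark}
Theorem \ref{T1} gives the linear decay rate $t^{-1/2}$ in a form suited to $L^2$ data. The solution itself need not be bounded. But for every $\delta>0$ and all large $t$ it is the sum of finitely many solitons, a function bounded by $C_\delta t^{-1/2}$, and a function of $L^2$ norm at most $\delta$.
\end{remark}

\begin{remark}
Theorem \ref{T3} shows that the classical phase cannot be used in Theorem \ref{T1}, even for smooth summable data. A distant piece of the profile enters $\nu$, and hence the logarithmic term in \eqref{phase}, whether or not it has yet met the rest of the solution. We do not know a closed formula for $\phi$ that is valid for all of $L^2$.
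\end{remark}

\begin{remark}
Our results give no rate of convergence, and so they complement the pointwise asymptotics of \cite{DVZ,GT} for rapidly decaying data. The singular and non-decaying profiles of \cite{GRR} are not covered, because the count in \eqref{mass} needs a finite $L^2$ norm.
\end{remark}

\end{document}
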